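\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{exa}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{quest}[theorem]{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\ord}{\operatorname{ord}}
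\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{From cusps to complete Calabi-Yau metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct complete Ricci-flat K\"ahler metrics on complements of singular anticanonical divisors in Fano manifolds. They are rescaled limits of the self-similar solutions through which the twisted K\"ahler-Ricci flow smooths these divisors. This solves Yau's problem for normal crossing divisors with at most $n-2$ linearly independent ample components, and for log canonical divisors that satisfy a valuative criterion. The criterion holds for every irreducible log canonical anticanonical divisor in a birationally superrigid Fano manifold. We also determine the growth of these metrics at infinity.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Finding canonical complete metrics on Zariski open sets is a central problem of K\"ahler geometry. Di Nezza, Guedj and Lu \cite{DGL26a,DGL26b} have proposed to produce complete metrics by running the twisted K\"ahler-Ricci flow from a singular current, and have shown that a normal crossing divisor is turned into a cusp. The purpose of this article is to let the twisting form tend to zero, and to extract complete Ricci-flat metrics from these cusps.

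\smallskip

Throughout, $X$ is a Fano manifold of dimension $n\geq 2$, and $D=(s=0)$ is an anticanonical divisor such that $(X,D)$ is log canonical. The affine manifold $M=X\setminus D$ carries the holomorphic volume form $\Omega=1/s$, and we set $\mu=i^{n^2}\Omega\wedge\overline\Omega$. A problem that goes back to Yau's ICM address \cite{Yau78} asks for a complete K\"ahler metric on $M$ with volume form $\mu$. We call this a \emph{complete Calabi-Yau metric}.

Tian and Yau \cite{TY90} solved the problem when $D$ is smooth (see \cite{Son26} for a recent variant). Collins and Li \cite{CL24} solved it when $n\geq3$ and $D$ has two smooth transverse components with proportional classes. They also proposed a strategy for normal crossing divisors with $k<n$ ample components, and Collins, Tong and Yau \cite{CTY24} solved the real Monge-Amp\`ere equation that arises when all the components are proportional. Our first result treats the opposite situation.

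\begin{thmA}
Assume that $D=D_1+\cdots+D_k$ has simple normal crossings, that $k\leq n-2$, and that the $D_i$ are ample with linearly independent classes in $H^2(X,\R)$. Then $M$ admits a complete Calabi-Yau metric.
\end{thmA}

The independence assumption means that $b_1(M)=0$. Together with \cite{CL24}, Theorem A settles Yau's problem for all simple normal crossing divisors with two ample components in dimension $n\geq4$.

\smallskip

We next allow arbitrary log canonical singularities. A \emph{log canonical place} is a prime divisor $E$ over $X$ along which $\Omega$ has a pole. The degree of a regular function $f\in\C[M]$ is the least $m\geq 0$ such that $fs^m$ is holomorphic on $X$.

\begin{thmB}
Assume that there is $c>0$ such that
\begin{equation}\label{star}\tag{$\star$}
-\ord_E f\ \geq\ c\,\ord_E(D)\,\deg f
\end{equation}
for all log canonical places $E$ and all nonzero $f\in\C[M]$. Then $M$ admits a complete Calabi-Yau metric.
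\end{thmB}

When $D$ is irreducible, \eqref{star} says that $\ord_E G\leq(1-c)\ord_E D$ for every effective $G\sim_\Q-K_X$ whose support does not contain $D$. It is thus a condition in the spirit of Tian's $\alpha$-invariant criterion \cite{Tia87}, to be tested on log canonical places only. It is trivially satisfied when $D$ is smooth. On an important class of Fano manifolds it holds whatever the singularities of $D$:

\begin{thmC}
If $X$ is birationally superrigid and $D$ is irreducible, then \eqref{star} holds. In particular, if $X\subset\PP^{n+1}$ is a smooth hypersurface of degree $n+1$, $n\geq3$, then the complement of every log canonical hyperplane section admits a complete Calabi-Yau metric.
\end{thmC}

This is reminiscent of the links between superrigidity and K-stability found in \cite{OO13,SZ19}. It applies to maximally degenerate divisors (Example \ref{exa:max}), which lie outside the range $k<n$ of \cite{CL24,CTY24}.

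\smallskip

The metrics come from the flow in the following way. Fix a K\"ahler form $\eta$ on $X$ and $T\geq1$. If a K\"ahler metric $\beta$ on $M$ satisfies
\begin{equation}\label{TKE}\tag{TKE}
\Ric(\beta)=-\beta+T^{-1}\eta,
\end{equation}
then $\omega_t=t\beta$ solves $\partial_t\omega_t=-\Ric(\omega_t)+T^{-1}\eta$. For $T=1$ and $\eta\in c_1(X)$, this is the self-similar solution that describes the smoothing of $[D]$ in \cite[Section 4.1]{DGL26b}. Let $d-1$ be the dimension of the dual complex of $(X,D)$, so that $d=k$ in Theorem A, and set
$$
\gamma=1+\frac dn\in(1,2].
$$

\begin{thmD}
Under the assumptions of Theorem A or B, there are K\"ahler forms $\eta_T$, ranging in a compact family, and complete solutions $\beta_T$ of the corresponding equations \eqref{TKE}, such that $(T^\gamma\beta_T)_{T\geq1}$ is relatively compact in ${\mathcal C}^\infty_{\rm loc}(M)$.

Every limit as $T\to+\infty$ is, up to a constant factor, a complete Calabi-Yau metric $dd^cu$. Given $o\in M$, it satisfies near infinity
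$$
u\asymp(-\log|s|^2)^{\gamma}\asymp\dist(o,\cdot)^2
\quad\text{and}\quad
{\rm Vol}\,B(o,r)\asymp r^{\frac{2nd}{n+d}}.
$$
\end{thmD}

For smooth $D$, the Tian-Yau metric has been obtained as a bubble of K\"ahler-Einstein metrics by Biquard and Guenancia \cite{BiG22} and by Li, Liu and Viaclovsky \cite{LLV26}. In our setting the limit is not known to exist beforehand and, in contrast with \cite{TY90,CL24}, we use no model metric at infinity. The price is that we obtain growth rates rather than asymptotic expansions, and no uniqueness.

\smallskip

The heart of the matter is a ${\mathcal C}^0$-estimate (Theorem \ref{thm:c0}). It is easy to prove at the scale $-\log|s|^2\sim T$, and we propagate it down to the unit scale. At the first scale where it would fail, the potentials converge to a convex function on the cone over the dual complex. The Ohsawa-Takegoshi theorem shows that this function inherits the inequalities satisfied by all regular functions (Proposition \ref{pro:hull}), and this forces it to grow at a universal rate. In Theorem A the potentials must first be prevented from drifting along the boundary, which we achieve by choosing $\eta_T$ through a fixed point argument.

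Comparing degenerating potentials with convex functions is a method developed by Y.~Li \cite{Li22}. Our two sets of assumptions are complex counterparts of the obliqueness conditions under which Collins and Tong \cite{CT25} control the sections of optimal transport maps between cones. Deducing completeness from a gradient estimate is an idea of Mok and Yau \cite{MY83}.

\section{Logarithmic volume forms}

\subsection{Notation}

We set $dd^c=\frac{i}{2\pi}\partial\overline\partial$. Fix a hermitian metric on $-K_X$ whose curvature $\theta$ is K\"ahler, and set $\chi=-\log|s|^2$. On $M$ we have $dd^c\chi=\theta$ and $\mu\asymp e^\chi\theta^n$. We let $k$ be the number of irreducible components of $D$.

\subsubsection{Log resolution}

Fix a projective log resolution $\pi:Y\to X$, isomorphic over $M$, and write $\pi^*D=\sum_{i=1}^l m_iE_i$. Blowing up strata if necessary, we assume that all the nonempty intersections $E_I=\bigcap_{i\in I}E_i$ are connected. In the setting of Theorem A we take $Y=X$, as the Lefschetz theorem allows.

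Let $s_i$ be a section defining $E_i$, and choose hermitian metrics such that $x_i:=-\log|s_i|^2\geq1$. On $M$, the form $\omega_i=dd^cx_i$ is the curvature of the corresponding metric. We write $x=(x_1,\dots,x_l)$, and $|y|=\sum_im_i|y_i|$ for $y\in\R^l$.

Let $P$ be the set of indices $i$ such that $\Omega$ has a pole along $E_i$. These poles are simple, and $d$ is the largest cardinality of a set $I\subset P$ with $E_I\neq\emptyset$. If $E_i=(z_i=0)$, $i\in J$, are the components through a point of $Y$, then near this point
\begin{equation}\label{eq:local}
\mu=g\prod_{i\in J\cap P}|z_i|^{-2}\,dV,
\end{equation}
where $g\geq0$ is smooth, and positive outside the components $E_i$ with $i\notin P$.

\subsubsection{An exhaustion function}

Fix $q$ such that $-qK_X$ is very ample, and general sections $\sigma_1,\dots,\sigma_n$ of this bundle. The map $F=(\sigma_i/s^q):M\to\C^n$ is finite. We set
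$$
\rho=\frac1q\log^+|F|^2\qquad\text{and}\qquad M_R=\{\rho\leq R\}.
$$
The function $\rho$ is continuous and plurisubharmonic (psh), with $\rho=\chi+O(1)=|x|+O(1)$. It follows from \eqref{eq:local} that
\begin{equation}\label{eq:volume}
\mu(M_R)\asymp R^d\qquad\text{for }R\geq1.
\end{equation}

\begin{lem}\label{lem:N}
Let $u\geq0$ be a continuous psh function on $M$, and set $N_u(r)=\max_{M_r}u$. The function $N_u$ is convex on $[0,+\infty)$. There is $C>0$, independent of $u$, such that for $r\geq4$,
\begin{align}
N_u(r-1)&\leq CN_u(0)+Cr\int_{M_r}dd^cu\wedge(dd^c\rho)^{n-1},\label{eq:jensen}\\
\int_{M_{r/4}}(dd^cu)^n&\leq C\,\big(N_u(r)/r\big)^n.\label{eq:cln}
\end{align}
\end{lem}

\begin{proof}
The maximum and the sum of $u$ over the fibers of $F$ are psh functions on $\C^n$. The first one gives the convexity of $N_u$. Let $\bar u(r)$ be the mean value of the second one on the sphere of radius $e^{qr/2}$. As $u\geq0$, Poisson's inequality gives $N_u(r-1)\leq C\bar u(r)$. The Lelong-Jensen formula bounds $\bar u(r)$ by the right hand side of \eqref{eq:jensen}.

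Set $h=N_u(r)$. The function $\max(u,h(4\rho/r-2))$ equals $u$ on $M_{r/2}$, and equals $h(4\rho/r-2)$ near $\partial M_r$. Stokes' theorem yields \eqref{eq:cln}.
\end{proof}

\subsection{Comparison principles}

We use the comparison principle of Bedford and Taylor (see \cite{GZbook}), in particular in the following form. If $u,\Psi$ are continuous psh functions on $M$ and $W=\{u<\Psi\}$ is relatively compact, then
\begin{equation}\label{eq:cp}
\int_W(dd^c\Psi)^j\wedge(dd^cu)^{n-j}\leq\int_W(dd^cu)^n,\qquad 0\leq j\leq n.
\end{equation}

\begin{lem}\label{lem:skoda}
There are $\alpha,C>0$ such that $\int_{M_R}e^{-\alpha\phi/R}d\mu\leq CR^d$ for all $R\geq1$ and all $\theta$-psh functions $\phi$ with $\sup_X\phi=0$.
\end{lem}

\begin{proof}
By \cite{Tia87} we can choose $\alpha$ such that $\int_Xe^{-4\alpha\phi}\theta^n\leq C$ for all such $\phi$. Since $\mu\leq Ce^R\theta^n$ on $M_R$, we get for $t\geq1/(2\alpha)$,
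$$
\mu(M_R\cap\{\phi<-tR\})\leq Ce^{R-4\alpha tR}\leq Ce^{-2\alpha t}.
$$
The claim follows from \eqref{eq:volume}.
\end{proof}

We need the uniform version \cite[Theorem A]{DGG23} of Ko\l odziej's estimate. Let $\eta$ be a K\"ahler form, and let $\nu$ and $f\nu$ be probability measures with bounded densities. Assume that $\|f\|_{L^2(\nu)}\leq A$, and that $\int e^{-\alpha\phi}d\nu\leq A$ for all $\eta$-psh $\phi$ with $\sup\phi=0$. Then the solution of $(\eta+dd^c\phi)^n=(\int_X\eta^n)f\nu$ has oscillation bounded in terms of $n,\alpha,A$ only.

\begin{lem}\label{lem:barrier}
Let $R\geq1$, let $W\subset M_R$ be a nonempty open set, and set $\delta=R^{-d}\mu(W)$. There is a locally bounded psh function $w$ on $M$ such that
$$
(dd^cw)^n\geq\mu\ \text{ on }W\qquad\text{and}\qquad -CR^\gamma\delta^{1/2n}\leq w\leq0\ \text{ on }M_R,
$$
where $C$ depends neither on $R$ nor on $W$.
\end{lem}

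\begin{proof}
Let $\nu$ be the normalized restriction of $\mu$ to $M_R$, and let $f$ be the multiple of $1+\delta^{-1/2}{\bf 1}_W$ with mean value $1$. Then $\|f\|_{L^2(\nu)}\leq C$ and $f\geq C^{-1}\delta^{-1/2}$ on $W$. By Lemma \ref{lem:skoda}, the above estimate applies uniformly to $\eta=\theta/R$. We obtain a $\theta$-psh function $\phi$ with $-CR\leq\phi\leq0$ and
$$
(\theta+dd^c\phi)^n\geq C^{-1}\delta^{-1/2}R^{-d}\mu\quad\text{on }W.
$$
It suffices to take $w=C'R^{d/n}\delta^{1/2n}(\phi+\chi-C'R)$ with $C'$ large.
\end{proof}

\begin{cor}\label{cor:stab}
Let $u,\Psi$ be continuous psh functions on $M$, with $(dd^cu)^n\leq C_0\mu$. If $W=\{u<\Psi\}$ is contained in $M_R$, $R\geq1$, then
$$
\Psi-u\leq CC_0^{1/n}R^\gamma\big(R^{-d}\mu(W)\big)^{1/2n}\quad\text{on }M.
$$
\end{cor}

\begin{proof}
The comparison principle on $W$ gives $u\geq\Psi+C_0^{1/n}w$ there.
\end{proof}

\subsection{Limits of complete metrics}

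The gradient estimate of Cheng and Yau \cite{CY75} reads as follows. On a complete manifold with $\Ric\geq-\e$, a positive harmonic function $h$ on $B(z,r)$ satisfies $|\nabla h|(z)\leq C(r^{-1}+\sqrt\e)h(z)$, where $C$ only depends on the dimension.

\begin{lem}\label{lem:gradient}
Let $\omega=dd^cu$ be a complete K\"ahler metric with $u\geq0$ and $\Ric(\omega)\geq-\e\omega$. Then $|\nabla u|^2\leq C_n(1+u)\big(1+\e(1+u)\big)$.
\end{lem}

\begin{proof}
The Laplacian of $u$ is a constant $c_n>0$. The function $u+c_n(r^2-t^2)/2$ is thus positive and harmonic on the product of the manifold with $\{|t|<r\}$. Apply the gradient estimate at $(z,0)$ with $r^2=1+u(z)$.
\end{proof}

\begin{prop}\label{pro:compact}
Let $W_j$ be open sets exhausting $M$, and let $dd^cu_j$ be complete K\"ahler metrics on $W_j$ such that
$$
(dd^cu_j)^n=e^{\e_ju_j-g_j}\mu .
$$
Assume that $0\leq\e_j\leq1$, and that the functions $g_j$ are psh and bounded in ${\mathcal C}^\infty_{\rm loc}(M)$. Assume also that $(u_j)$ is locally uniformly bounded from above, and that $u_j\geq\Phi$ for a fixed continuous exhaustion function $\Phi\geq0$ of $M$.

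Then a subsequence of $(u_j)$ converges in ${\mathcal C}^\infty_{\rm loc}(M)$ to a function $u$, and $dd^cu$ is a complete K\"ahler metric on $M$.
\end{prop}

\begin{proof}
We have $\Ric(dd^cu_j)\geq-dd^cu_j$, so $\log(1+u_j)$ is uniformly Lipschitz for the metric $dd^cu_j$. Since $u_j\geq\Phi$, the unit balls centered on a given compact set $K$ stay in a fixed compact subset of $M$.

The coordinates of an affine embedding of $M$ are therefore uniformly bounded on these balls. Their real and imaginary parts are harmonic, so their gradients are uniformly bounded on $K$. This means that $dd^cu_j\geq c_K\theta$ on $K$, and the equation gives $dd^cu_j\leq C_K\theta$. The complex Evans-Krylov estimate \cite{Wan12} and Schauder theory give bounds of all orders.

For the limit metric, $\log(1+u)$ is a Lipschitz exhaustion function. This metric is thus complete.
\end{proof}

\section{Self-similar solutions}

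\subsection{Admissible potentials}

Let $\eta$ be a K\"ahler form on $X$ that has a potential $\chi_\eta$ on $M$. We solve \eqref{TKE} by setting $\beta=T^{-1}\eta+dd^c\psi$, where
\begin{equation}\label{eq:MA}
(T^{-1}\eta+dd^c\psi)^n=T^{-n-d}e^\psi\mu\quad\text{on }M.
\end{equation}
The \emph{normalized potential} of $\beta$ is
\begin{equation}\label{eq:u}
u=T^\gamma\big(w-\inf_Mw\big),\qquad\text{where }w=\psi+T^{-1}\chi_\eta .
\end{equation}
It satisfies $dd^cu=T^\gamma\beta$ and $(dd^cu)^n=e^\psi\mu$. The next definition records what can be seen at the scale $\rho\sim T$.

\begin{defi}\label{def:adm}
Let $T\geq1$ and $C_0\geq2$. A smooth strictly psh function $u$ on $M$ is \emph{$(T,C_0)$-admissible} if $\inf_Mu=0$ and
\begin{enumerate}
\item[(a)] $(dd^cu)^n\leq C_0\mu$ on $M$, and $(dd^cu)^n\geq C_0^{-1}\mu$ on $M_T$;
\item[(b)] $C_0^{-1}T^{\gamma-1}\rho-C_0T^\gamma\leq u\leq C_0T^{\gamma-1}(\rho+T)$ on $M$.
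\end{enumerate}
\end{defi}

Our barriers are the Poincar\'e potentials $\psi_\kappa=-2\sum_{i\in P}\log(\kappa+x_i/T)$, $\kappa>0$. They satisfy
\begin{equation}\label{eq:hess}
T\,dd^c\psi_\kappa=-\sum_{i\in P}\frac{2\,\omega_i}{\kappa+x_i/T}+\frac2T\sum_{i\in P}\frac{dx_i\wedge d^cx_i}{(\kappa+x_i/T)^2}.
\end{equation}

\begin{lem}\label{lem:sub}
Let $\omega_Y$ range in a compact family of K\"ahler forms on $Y$. There are $\kappa\geq1$ and $c>0$ such that, for all $T\geq1$, the form $T^{-1}\omega_Y+dd^c\psi_\kappa$ is K\"ahler on $M$ and
$$
(T^{-1}\omega_Y+dd^c\psi_\kappa)^n\geq c\,T^{-n-d}e^{\psi_\kappa}\mu .
$$
\end{lem}

\begin{proof}
For $\kappa$ large, the first term in \eqref{eq:hess} is at least $-\omega_Y/2$. Fix a point of $Y$, and let $I$ be the set of $i\in P$ such that $E_i$ contains it. By \eqref{eq:local}, near this point
$$
\omega_Y^{n-|I|}\wedge\bigwedge_{i\in I}dx_i\wedge d^cx_i\geq c\mu .
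$$
Keep only this term in the binomial expansion, and use $|I|\leq d$, $T\geq1$ and $\kappa\geq1$.
\end{proof}

\subsection{Log canonical divisors}

\begin{prop}\label{pro:lc}
For $\eta=\theta$, $\chi_\eta=\chi$ and $T\geq1$, equation \eqref{eq:MA} has a smooth solution such that $\beta$ is complete and
$$
-\frac{\chi}{2T}-C\leq\psi\leq C,
$$
with $C$ independent of $T$. In particular its normalized potential is $(T,C_0)$-admissible, with $C_0$ independent of $T$.
\end{prop}

\begin{proof}
In terms of $w$, the equation reads $(dd^cw)^n=e^w\nu$ with $\nu=T^{-n-d}e^{-\chi/T}\mu$.

Subtracting a small effective exceptional divisor from $\pi^*c_1(X)$ gives a K\"ahler class. There is thus a K\"ahler form $\omega_Y$ on $Y$ that has a potential $\chi'$ on $M$ with $\frac34\chi-C\leq\chi'\leq\chi+C$. By Lemma \ref{lem:sub}, the function $w_-=\chi'/T+\psi_\kappa-C'$ is a subsolution when $C'$ is large. It satisfies $w_-\geq\chi/(2T)-C$.

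For a large regular value $R$ of $\chi$, the domain $W_R=\{\chi<R\}$ is strictly pseudoconvex. By \cite{CY80}, the equation has a smooth solution $w_R$ on $W_R$ which tends to $+\infty$ at the boundary, and $dd^cw_R$ is complete. The maximum principle shows that $w_R\geq w_-$ and that $w_R$ decreases with $R$. By Proposition \ref{pro:compact}, $w_R$ converges to a smooth solution $w\geq w_-$ on $M$, and $dd^cw$ is complete.

It remains to bound $\psi=w-\chi/T$ from above. Near a smooth point of $D=(z_1=0)$, let $\chi_0$ be a smooth local potential of $\theta$, and set $w'=\psi+\chi_0/T$. Every nearby point of $M$ is the center of a ball of fixed radius in the coordinates $(\log z_1,z_2,\dots,z_n)$. On this ball, rescaled to $\{|\zeta|<1\}$, we have $(dd^cw')^n\geq c_Te^{w'}dV$. Comparing $w'$ with $-(n+1)\log(1-|\zeta|^2)$ bounds $w'$ from above at the center.

Thus $\psi$ is locally bounded from above near the smooth part of $D$. The singular part of $D$ has codimension at least $2$ in $X$, so $T\psi$ extends as a $\theta$-psh function on $X$. Therefore
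$$
T^{-d}\int_Me^\psi d\mu=\int_M(\theta+T\,dd^c\psi)^n\leq\int_X\theta^n .
$$
By Lemma \ref{lem:skoda}, we have $\psi\geq\sup_X\psi-C$ on a subset of $M_T$ of measure at least $\mu(M_T)/2$. We conclude that $\sup_X\psi\leq C$.
\end{proof}

\begin{remark}
This solution dominates all subsolutions, so it coincides with the finite energy solution of \cite{BG14} that is used in \cite{DGL26b}. We will not need this fact. See \cite{FS26} for the metric geometry of such solutions on general log canonical pairs.
\end{remark}

\subsection{Ample components}

We now work in the setting of Theorem A. Thus $Y=X$, $d=l=k$ and $P=\{1,\dots,k\}$. We choose the hermitian metrics so that each $\omega_i$ is K\"ahler. For $0\leq\delta<1/k$ we set
$$
\Sigma_\delta=\Big\{a\in\R^k,\ a_i\geq\delta,\ \sum_ia_i=1\Big\},\qquad \eta_a=\sum_ia_i\omega_i,\qquad\chi_{\eta_a}=\sum_ia_ix_i .
$$
By \cite{Kob84,TY87} (see also \cite[Section 2.1]{DGL26a}), equation \eqref{eq:MA} with $\eta=\eta_a$ has a unique smooth solution $\psi^a$ such that $\psi^a+2\sum_i\log x_i$ is bounded. The metric $\beta^a$ is of Poincar\'e type: it is complete, has bounded curvature, and dominates a multiple of $\theta$. The Omori-Yau maximum principle thus applies to bounded functions.

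\subsubsection{Uniform estimates}

\begin{lem}\label{lem:top}
Uniformly in $a\in\Sigma_0$ and $T\geq1$,
$$
\psi^a=-2\sum_i\log(1+x_i/T)+O(1).
$$
For fixed $T$, the map $a\mapsto\psi^a$ is continuous for the topology of uniform convergence.
\end{lem}

\begin{proof}
The lower bound follows from Lemma \ref{lem:sub} and the maximum principle.

For the upper bound, choose $\kappa>0$ such that $\kappa\eta_a\leq\omega_i$ for all $i$ and $a$, and set $\beta_+=T^{-1}\eta_a+dd^c\psi_\kappa$. There is a maximizing sequence for $\psi^a-\psi_\kappa$ along which $\beta_+\geq(1-o(1))\beta^a>0$. At each of its points, evaluate $\beta_+$ on a nonzero vector annihilated by all the forms $\partial x_i$, which exists since $k<n$. By \eqref{eq:hess} we find $x_i\geq\kappa T$ for all $i$, hence $e^{-x_i}\leq CT^{-1}(\kappa+x_i/T)^{-2}$. On the other hand $dx_i\wedge d^cx_i\leq Ce^{x_i}\theta$, so for every $I$,
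\begin{equation}\label{eq:wedge}
\theta^{n-|I|}\wedge\bigwedge_{i\in I}dx_i\wedge d^cx_i\leq C\prod_{i\notin I}e^{-x_i}\,\mu .
\end{equation}
We infer that $\beta_+^n\leq CT^{-n-k}e^{\psi_\kappa}\mu$ along the sequence. Thus $\psi^a\leq\psi_\kappa+C$.

Finally, if $a'$ is close to $a$, then $T^{-1}\eta_{a'}+dd^c\psi^a$ lies between $(1-\e)\beta^a$ and $(1+\e)\beta^a$. The maximum principle gives $|\psi^{a'}-\psi^a|=O(\e)$.
\end{proof}

\subsubsection{Choice of the twisting form}

\begin{defi}
Fix $\xi\in\R^k_{>0}$. An admissible function $u$ is \emph{$\xi$-balanced} if the barycenter of $x$, with respect to the measure $\big(N_u(0)-4k\,u\big)_+\,\mu$, lies on the ray $\R_{>0}\,\xi$.
\end{defi}

This measure is nonzero and compactly supported, since $u$ is an exhaustion function and $N_u(0)>0=\inf u$.

\begin{prop}\label{pro:balanced}
Given $\xi$, there are $\delta>0$ and $C_0$ with the following property. For every $T\geq1$ there is $a\in\Sigma_\delta$ such that the normalized potential $u_a$ of $\beta^a$ is $(T,C_0)$-admissible and $\xi$-balanced.
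\end{prop}

\begin{proof}
Admissibility for all $a\in\Sigma_\delta$, with $C_0=C_0(\delta)$, follows from Lemma \ref{lem:top}. For $0<b\leq1$ and $t\geq0$ set
$$
\phi_b(t)=bt-2\log(1+t)+2\log(2/b)-2+b .
$$
This function has minimum $0$, and $\phi_b(0)=2\log(1/b)+O(1)$. The $D_i$ meet transversally at a common point, so $x(M)$ is at bounded Hausdorff distance from $\R^k_{\geq0}$. With $y=x/T$, Lemma \ref{lem:top} thus gives
$$
T^{-\gamma}u_a=\sum_i\phi_{a_i}(y_i)+O(1),\qquad T^{-\gamma}N_{u_a}(0)\leq2k\log(1/\delta)+O(1),
$$
where the errors do not depend on $\delta$, $a$, $T$.

On the support of $\nu_a=(N_{u_a}(0)-4ku_a)_+\mu$ we therefore have $\phi_{a_i}(y_i)\leq\frac12\log(1/\delta)+C$ for all $i$. This forces $1+y_i\geq C^{-1}\delta^{-3/4}$ if $a_i=\delta$, and $y_j\leq C\log(1/\delta)+C$ if $a_j\geq1/k$. Set $b_i(a)=\xi_i^{-1}\int x_i\,d\nu_a$. Fixing $\delta$ small enough, we obtain
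\begin{equation}\label{eq:bdry}
a_i=\delta\ \text{ and }\ a_j\geq1/k\quad\Longrightarrow\quad b_j(a)<b_i(a).
\end{equation}

The map $b:\Sigma_\delta\to\R^k$ is continuous. By Brouwer's theorem, some $a\in\Sigma_\delta$ is the nearest point of $\Sigma_\delta$ to $a+b(a)$. This point maximizes the linear form $\langle b(a),\cdot\rangle$ on $\Sigma_\delta$, so $b_j(a)=\max_ib_i(a)$ whenever $a_j>\delta$. Since $a_j\geq1/k$ for some $j$, \eqref{eq:bdry} shows that no $a_i$ equals $\delta$. All the $b_i(a)$ are thus equal.
\end{proof}

\section{Tropical limits}\label{sec:trop}

In this section we fix a sequence $R_j\to+\infty$, and continuous psh functions $v_j$ on $M$ such that
\begin{equation}\label{eq:growth}
0\leq v_j\leq C(1+\rho/R_j)^2 .
\end{equation}

\subsection{Convergence to a convex function}

Let $I\subset P$ be such that $|I|=d$ and $E_I\neq\emptyset$. We let $\cC_I\subset\R^l$ be the cone of points $y$ with $y_i>0$ for $i\in I$, and $y_i=0$ otherwise. The union of these cones is denoted by $\cC$.

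Let $E_I^\circ$ be the complement in $E_I$ of the other boundary components. An \emph{$I$-chart} is a system of coordinates $z=(z',z'')$, $z'=(z_i)_{i\in I}$, centered at a point of $E_I^\circ$ and defined near the closed unit polydisc, in which $E_i=(z_i=0)$ for $i\in I$ and no other boundary component appears. For $y\in\cC_I$ and $R$ large, the corresponding \emph{block} is
$$
\cB_R(y)=\Big\{\big|\log|z_i|^2+Ry_i\big|\leq1\text{ for }i\in I,\ \ |z''|\leq1/2\Big\}.
$$
On this set $x=Ry+O(1)$ and $\rho=R|y|+O(1)$.

\begin{prop}\label{pro:trop}
After extracting a subsequence, there is a function $U:\cC\to\R_{\geq0}$, convex on each cone $\cC_I$, with the following properties.
\begin{enumerate}
\item If $y_j\to y$ in $\cC_I$, then $\max_{\cB_{R_j}(y_j)}v_j\to U(y)$ in every $I$-chart.
\item The image of $R_j^{-d}\mu$ under $(x/R_j,v_j)$ converges weakly to the image of $dy$ under $y\mapsto(y,U(y))$. Here $dy$ is a positive multiple of Lebesgue measure on each $\cC_I$.
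\end{enumerate}
\end{prop}

\begin{proof}
Fix one $I$-chart. The functions $y\mapsto\max_{\cB_{R_j}(y)}v_j$ are convex because $v_j$ is psh, and they are locally uniformly bounded. We can assume that they converge locally uniformly on $\cC_I$ to a convex function $U$.

Let $y_j\to y$. In any $I$-chart consider the psh functions
$$
\tilde v_j(\zeta,z'')=v_j\big((e^{\zeta_i-R_jy_{j,i}/2})_{i\in I},z''\big),
$$
whose domains exhaust $\C^I\times\{|z''|<1\}$. From any subsequence we can extract one that converges in $L^1_{\rm loc}$ in all the charts of a countable atlas. By \eqref{eq:growth} the limits are psh with values in $[0,C(1+|y|)^2]$, hence they do not depend on $\zeta$.

In the variables $(\zeta,z'')$, the changes of charts converge to maps that lift the changes of charts of $E_I^\circ$. The limits thus glue to a bounded psh function on $E_I^\circ$. It extends to the compact connected manifold $E_I$, so it is constant. By Hartogs' lemma, the maximum of $v_j$ on $\cB_{R_j}(y_j)$ tends to this constant in every chart. The constant is therefore $U(y)$. This proves (1), and shows that $\tilde v_j\to U(y)$ in $L^1_{\rm loc}$ along the whole sequence.

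Fix $K$ and $\e>0$. By \eqref{eq:local}, the set $M_{KR_j}$ is covered, up to a set of measure at most $\e R_j^d$ for $j$ large, by the blocks $\cB_{R_j}(y)$ of finitely many charts, with $y$ in a compact subset of $\cC$. In an $I$-chart we have $\mu=(g(0,z'')+O(|z'|))\prod_{i\in I}|z_i|^{-2}dV$ with $g>0$. Property (2) now follows from the convergence of $\tilde v_j$, by Fubini's theorem and dominated convergence.
\end{proof}

\subsection{Comparison with valuations}

Let $f\in\C[M]$ be nonzero, and expand $f=\sum_pc_p(z'')\,z'^{-p}$ in an $I$-chart. For $y\in\cC_I$ we set
$$
\tau_f(y)=\max\{p\cdot y,\ c_p\not\equiv0\}.
$$
Thus $-\tau_f(y)$ is the value on $f$ of the monomial valuation with weights $y$. It does not depend on the chart, and it is continuous and homogeneous in $y$. The \emph{initial form} of $f$ is the sum of the terms with $p\cdot y=\tau_f(y)$. Observe that
\begin{equation}\label{eq:fbound}
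\log|f|^2\leq R\,\tau_f(y)+O(1)\ \text{ on }\cB_R(y),\qquad \log|f|^2\leq\rho\deg f+O(1)\ \text{ on }M.
\end{equation}

We use the following standard consequence of the Ohsawa-Takegoshi theorem and H\"ormander's estimates (see \cite{OT87,Dem92}). There are $m_0\in\N$ and $C>0$ such that, for all $A\in\N$, all $z\in M$ and all continuous psh functions $\phi\leq A\rho+O(1)$ on $M$, there is $f\in\C[M]$ with
\begin{equation}\label{eq:OT}
\deg f\leq A+m_0,\qquad|f(z)|^2\geq e^{\phi(z)},\qquad\int_M|f|^2e^{-\phi-m_0\rho}\,\theta^n\leq C.
\end{equation}

\begin{prop}\label{pro:hull}
Let $y\in\cC$, and let $p_j\in M$ be points with $\rho(p_j)=O(R_j)$. Assume that
$$
\limsup_jR_j^{-1}\log|f(p_j)|^2\leq\tau_f(y)\quad\text{for all nonzero }f\in\C[M].
$$
Then $\limsup_jv_j(p_j)\leq U(y)$.
\end{prop}

\begin{proof}
Fix $B$ such that $p_j$ and $\cB_j=\cB_{R_j}(y)$ lie in $M_{BR_j}$, and fix an integer $A$ larger than $N_{v_j}((B+1)R_j)$ for all $j$. Define $\hat v_j=\max(v_j,A(\rho/R_j-B))$ on $M_{(B+1)R_j}$, and $\hat v_j=A(\rho/R_j-B)$ outside. This function is psh, and equals $v_j$ on $M_{BR_j}$.

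Fix $m\geq1$ and apply \eqref{eq:OT} to $\phi=mR_j\hat v_j$ at the point $p_j$. We get functions $f_j$ in the finite dimensional space $V$ of regular functions of degree at most $mA+m_0$. Since $\mu\leq Ce^\rho\theta^n$, Proposition \ref{pro:trop} gives
$$
mR_jv_j(p_j)\leq\log|f_j(p_j)|^2,\qquad
\log\int_{\cB_j}|f_j|^2d\mu\leq\big(mU(y)+(m_0+1)|y|+o(1)\big)R_j .
$$

Choose a basis $(g_\alpha)$ of $V$ adapted to the filtration by $\tau_\bullet(y)$. The initial forms of the $g_\alpha$ are linearly independent. In the variables $(\zeta,z'')$, they are the limits of the functions $e^{-R_j\tau_{g_\alpha}(y)/2}g_\alpha$. Writing $f_j=\sum_\alpha a_{j\alpha}g_\alpha$, we infer that for $j$ large
$$
\max_\alpha|a_{j\alpha}|^2e^{R_j\tau_{g_\alpha}(y)}\leq C_m\int_{\cB_j}|f_j|^2d\mu .
$$
By the assumption applied to the $g_\alpha$, the left hand side is at least $e^{-o(R_j)}|f_j(p_j)|^2$. Therefore $\limsup_jv_j(p_j)\leq U(y)+(m_0+1)|y|/m$. We conclude by letting $m\to+\infty$.
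\end{proof}

\subsection{Two geometric situations}

\begin{cor}\label{cor:star}
If \eqref{star} holds, then $\limsup_jN_{v_j}(c|y|R_j)\leq U(y)$ for all $y\in\cC$.
\end{cor}

\begin{proof}
A primitive lattice point $y\in\cC$ defines a log canonical place $E$, with $\ord_E(D)=|y|$ and $-\ord_Ef=\tau_f(y)$. By homogeneity and continuity, $\tau_f(y)\geq c|y|\deg f$ on $\cC$. By \eqref{eq:fbound}, Proposition \ref{pro:hull} applies to any points $p_j\in M_{c|y|R_j}$.
\end{proof}

In the setting of Theorem A we have $\cC=\R^k_{>0}$, and $Z=D_1\cap\dots\cap D_k$ is a connected manifold of dimension $n-k\geq2$. We set
$$
\cK=\Big\{\big(D_i\cdot\alpha^{n-k-1}\cdot Z\big)_{1\leq i\leq k},\ \alpha\text{ a K\"ahler class on }Z\Big\}\subset\cC .
$$

\begin{cor}\label{cor:ample}
In the setting of Theorem A, the cone $\cK$ is open. For all $y\in\cC$ and $\xi\in\cK$,
$$
U(y)\leq U(y+\xi)\qquad\text{and}\qquad\limsup_jN_{v_j}(0)\leq U(\xi).
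$$
\end{cor}

\begin{proof}
By the Lefschetz theorem, the classes $D_i|_Z$ are linearly independent. By the hard Lefschetz theorem, the pairing $(\sigma,\sigma')\mapsto\sigma\cdot\sigma'\cdot\alpha^{n-k-2}$ is nondegenerate on $H^{1,1}(Z,\R)$. The map that defines $\cK$ is thus a submersion, and $\cK$ is open.

Let $f\neq0$, and assume that $y$ has rationally independent coordinates. The initial form of $f$ is then a single term $c_pz'^{-p}$. A change of charts multiplies it by a unit and adds terms of lower weight, and the coefficients $c_p$ glue to a nonzero section of ${\mathcal O}(\sum_ip_iD_i)|_Z$. Hence $p\cdot\xi\geq0$. It follows that
$$
\tau_f(\xi)\geq0\qquad\text{and}\qquad\tau_f(y+\xi)\geq p\cdot(y+\xi)\geq\tau_f(y).
$$
The last inequality extends to all $y$ by continuity. We conclude by applying Proposition \ref{pro:hull} at $y+\xi$ to points where $v_j$ is maximal on $\cB_{R_j}(y)$, and at $\xi$ to points of $M_0$.
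\end{proof}

\section{The ${\mathcal C}^0$-estimate}

In this section we assume that the hypotheses of Theorem A or those of Theorem B hold. In the first case we fix $\xi_0\in\cK$, and \emph{all admissible functions are assumed to be $\xi_0$-balanced}. Our goal is the following estimate.

\begin{theorem}\label{thm:c0}
Given $C_0$, there is $C>0$ such that for all $T\geq1$, every $(T,C_0)$-admissible function $u$ satisfies
$$
C^{-1}\min(\rho^\gamma,T^{\gamma-1}\rho)-C\leq u\leq C(1+\rho)^\gamma\quad\text{on }M.
$$
\end{theorem}

We fix $C_0$ and set $c_0=1/(8C_0^2)$. Constants may depend on $C_0$. Those that depend on the parameter $\Lambda$ below carry a subscript $\Lambda$.

\subsection{Induction on the scale}

\begin{defi}
Let $\Lambda\geq C_0^2$ and $R\geq1$. A $(T,C_0)$-admissible function $u$ satisfies $H_\Lambda(R)$ if
$$
N_u(0)\leq R^\gamma\qquad\text{and}\qquad\{u\leq r^\gamma\}\subset M_{\Lambda r}\ \text{ for all }r\in[R,T].
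$$
\end{defi}

This property is preserved when $R$ increases, and it holds for $R=C_0T$ by Definition \ref{def:adm}(b). Together with (b), it implies
\begin{equation}\label{eq:lower}
u\geq\Big(\frac{\rho}{2\Lambda}\Big)^\gamma\ \text{ if }2\Lambda R\leq\rho\leq2C_0^2T,\qquad
u\geq\frac{T^{\gamma-1}\rho}{2C_0}\ \text{ if }\rho\geq2C_0^2T.
\end{equation}

\begin{lem}\label{lem:confine}
There is $K_\Lambda\geq1$ such that, if $u$ satisfies $H_\Lambda(R)$ with $R\leq2C_0T$, then
$$
\{u<c_0R^{\gamma-1}\rho+2R^\gamma\}\subset M_{K_\Lambda R}.
$$
\end{lem}

\begin{proof}
We use \eqref{eq:lower}. In the first range the claim follows from $\gamma>1$. In the second range we have $u\geq2c_0R^{\gamma-1}\rho$, so $\rho\leq2R/c_0$ on the set under consideration.
\end{proof}

These lower bounds imply an upper bound.

\begin{lem}\label{lem:upper}
There is $L_\Lambda$ such that, if $u$ satisfies $H_\Lambda(R)$ with $R\geq6$, then $N_u(r)\leq L_\Lambda r^\gamma$ for all $r\geq R$.
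\end{lem}

\begin{proof}
We have $N_u(r)\leq2C_0r^\gamma$ for $r\geq T$. Suppose that the conclusion fails for a constant $L>2C_0$, and let $r\in[R,T]$ be the largest number such that $N_u(r)=Lr^\gamma$. Then $N_u(2r)\leq4N_u(r)$, and convexity gives
$$
N_u(r)-N_u(r-1)\leq\frac{N_u(2r)-N_u(r)}r\leq\frac12N_u(r).
$$

Set $t=L^{1/\gamma}r$, so that $N_u(r)=t^\gamma$ and $R\leq t\leq2C_0T$. The set $W=\{u<c_0t^{\gamma-1}\rho+2t^\gamma\}$ contains $M_r$, and it is contained in $M_{K_\Lambda t}$ by Lemma \ref{lem:confine}. By \eqref{eq:cp} and \eqref{eq:volume},
$$
(c_0t^{\gamma-1})^{n-1}\int_{M_r}dd^cu\wedge(dd^c\rho)^{n-1}\leq C_0\,\mu(W)\leq C_\Lambda t^d=C_\Lambda t^{n(\gamma-1)}.
$$
Now \eqref{eq:jensen} yields $t^\gamma/2\leq N_u(r-1)\leq Cr^\gamma+C_\Lambda r\,t^{\gamma-1}$. This bounds $t/r$, hence $L$, in terms of $\Lambda$.
\end{proof}

\subsection{Analysis of the limit}\label{sec:limit}

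Consider $(T_j,C_0)$-admissible functions $u_j$ that satisfy $H_\Lambda(R_j)$, where $R_j\leq C_0T_j$ and $R_j\to+\infty$. By Lemma \ref{lem:upper}, the functions $v_j=R_j^{-\gamma}u_j$ satisfy \eqref{eq:growth}. We extract a subsequence such that Proposition \ref{pro:trop} holds with limit $U$, and such that $N_{v_j}(0)$ converges to some $\vartheta\in[0,1]$.

\subsubsection{Position of the minimum}

\begin{lem}\label{lem:vertex}
One has $\vartheta=0$, and $U(ty)\leq tU(y)$ for all $y\in\cC$ and $0<t\leq1$.
\end{lem}

\begin{proof}
Suppose that $\vartheta>0$. The set $W_j=\{v_j<\vartheta/(8k)\}$ lies in $M_{K_\Lambda R_j}$, and $\inf v_j=0$. Corollary \ref{cor:stab}, applied with a constant function $\Psi$, shows that $R_j^{-d}\mu(W_j)$ stays away from zero. By Proposition \ref{pro:trop}(2), the set $\{U\leq\vartheta/(8k)\}$ has positive measure.

If \eqref{star} holds, Corollary \ref{cor:star} gives $U\geq\vartheta$ on $\cC$, a contradiction.

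In the setting of Theorem A, consider the images under $x/R_j$ of the measures $R_j^{-d}(N_{v_j}(0)-4kv_j)_+\mu$. They have uniformly bounded supports, and converge to the nonzero measure $(\vartheta-4kU)_+dy$. The barycenter $b\in\cC$ of the latter satisfies $U(b)\leq\vartheta/(4k)$ by convexity. Since the $u_j$ are balanced, $b$ lies in $\R_{>0}\,\xi_0\subset\cK$. Corollary \ref{cor:ample} then gives $U(b)\geq\vartheta$, a contradiction.

Thus $\vartheta=0$. By the convexity of $N_{v_j}$, we get for $t$ small
$$
U(ty)\leq\limsup_jN_{v_j}(2t|y|R_j)\leq C_\Lambda t|y| .
$$
The convex function $t\mapsto U(ty)$ therefore tends to $0$ as $t\to0$, and the last claim follows.
\end{proof}

\subsubsection{A universal lower bound}

The point of the next statement is that its constants do not depend on $\Lambda$.

\begin{prop}\label{pro:universal}
There are $\la\geq1/c_0$ and $K_0\geq1$, which depend neither on $\Lambda$ nor on the sequence $(u_j)$, with the following property. If $T_j\geq K_0R_j$ for all $j$, then $U(y)\geq1$ for all $y\in\cC$ with $|y|=\la$.
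\end{prop}

\begin{proof}
Assume first that \eqref{star} holds. By \eqref{eq:cln}, \eqref{eq:volume} and Definition \ref{def:adm}(a), we have $N_{u_j}(r)\geq c_1r^\gamma$ for $4\leq r\leq T_j$. Corollary \ref{cor:star} gives $U(y)\geq c_1(c|y|)^\gamma$ as long as $c|y|\leq K_0$. It suffices to take $\la$ large and $K_0\geq c\la$.

\smallskip

We now work in the setting of Theorem A, and proceed in three steps.

\smallskip

\noindent{\it Step 1. The set $\{U\leq1\}$ reaches away from each face of $\cC$.}
As the $\omega_i$ are K\"ahler, we can fix $\e_0\in(0,1)$ such that the linear forms $\ell_i(y)=y_i-\e_0|y|$ define strictly psh functions $\ell_i(x)$, with $dd^c\ell_i(x)$ a K\"ahler form on $X$. Fix $i$ and $\e\in(0,1]$, and set
$$
W_j=\{v_j<c_0\,\ell_i(x/R_j)+\e\}.
$$
For $j$ large, $W_j$ contains $M_0$ by Lemma \ref{lem:vertex}, and is contained in $M_{K_\Lambda R_j}$ by Lemma \ref{lem:confine}. By \eqref{eq:cp},
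$$
C_0\,\mu(W_j)\geq(c_0R_j^{\gamma-1})^n\int_{M_0}(dd^c\ell_i(x))^n ,
$$
that is $\mu(W_j)\geq c_1R_j^d$ with $c_1>0$ independent of $\e$ and $\Lambda$. By \eqref{eq:volume} there is $r_1\in(0,1)$, depending only on $c_1$, such that $W_j\cap\{|x|\geq r_1R_j\}$ has measure at least $c_1R_j^d/2$.

We choose $\e=c_0\e_0r_1/2$. Proposition \ref{pro:trop}(2) provides $y\in\cC$ with $|y|\geq r_1$ and $0\leq U(y)\leq c_0\ell_i(y)+\e$. It follows that $y_i\geq\e_0|y|/2$ and $U(y)\leq|y|$. By Lemma \ref{lem:vertex}, the point $y^{(i)}=r_1y/|y|$ satisfies
$$
|y^{(i)}|=r_1,\qquad y^{(i)}_i\geq\e_0r_1/2,\qquad U(y^{(i)})\leq1 .
$$

\noindent{\it Step 2. The set $\{U\leq1\}$ contains a ball of definite size.}
Let $y^*$ be the average of the points $y^{(i)}$. Then $U(y^*)\leq1$, and all the coordinates of $y^*$ lie in $[\e_0r_1/(2k),r_1]$. By Corollary \ref{cor:ample}, $U\leq1$ on $\cC\cap(y^*-\cK)$. Since $\cK$ is an open cone, this set contains a closed euclidean ball $B\subset\{|y|\leq1\}$ whose radius $r_2>0$ does not depend on $\Lambda$.

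\smallskip

\noindent{\it Step 3. The set $\{U\leq1\}$ is not too long.}
Let $\la\geq2$ and $K_0=\la+1$. Suppose that $U(y)\leq1$ for some $y\in\cC$ with $|y|=\la$. Then $U\leq1$ on the convex hull of $B\cup\{y\}$. This hull contains a closed ellipsoid ${\mathcal E}\subset\cC$ with one semi-axis at least $\la/C$, and all the others equal to $r_2/4$.

Write ${\mathcal E}=\{\Theta\leq2\}$, where $\Theta\geq0$ is a quadratic polynomial that vanishes at the center of ${\mathcal E}$. Then $|\nabla\Theta|\leq C$ on ${\mathcal E}$ and $\det D^2\Theta\leq C\la^{-2}$.

Consider $v_j-\Theta(x/R_j)$ on the compact set $\{x/R_j\in{\mathcal E}\}$. By Proposition \ref{pro:trop}(1) and the compactness of $Z$, we have $v_j\leq1+o(1)$ on this set. The function is thus at most $-1+o(1)$ where $\Theta(x/R_j)=2$. It is at least $-o(1)$ on a block over the center of ${\mathcal E}$. Hence it has an interior maximum, at which
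$$
0<dd^cv_j\leq dd^c\big(\Theta(x/R_j)\big)\leq\frac{C}{R_j}\,\theta+\frac1{R_j^2}\sum_{i,i'}\Theta_{ii'}\,dx_i\wedge d^cx_{i'} .
$$
The last form is semipositive of rank at most $k$. We take the $n$-th power and use \eqref{eq:wedge}. As all the $x_i$ are comparable to $R_j$, the terms that involve fewer than $k$ factors of this form are exponentially small. We get
$$
(dd^cv_j)^n\leq CR_j^{-n-k}\big(\det D^2\Theta+o(1)\big)\mu .
$$
On the other hand the maximum point lies in $M_{T_j}$, where $(dd^cv_j)^n\geq C_0^{-1}R_j^{-n-k}\mu$. Thus $\la\leq C$, with $C$ independent of $\Lambda$. Any $\la>\max(C,2,1/c_0)$ has the required property.
\end{proof}

\subsection{Proof of Theorem \ref{thm:c0}}

Let $\la$ and $K_0$ be given by Proposition \ref{pro:universal}, and set
$$
\Lambda=\max(8\la,\,4C_0^2K_0).
$$
We claim that there is $R_0\geq6$ such that all admissible functions satisfy $H_\Lambda(R_0)$. The theorem then follows from \eqref{eq:lower} and Lemma \ref{lem:upper}.

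If the claim fails, there are $(T_j,C_0)$-admissible functions $u_j$, and $R_j\leq C_0T_j$ with $R_j\to+\infty$, such that $u_j$ satisfies $H_\Lambda(R_j)$ but not $H_\Lambda(R_j/2)$. We use the notation of Section \ref{sec:limit}. By Lemma \ref{lem:vertex}, we have $N_{u_j}(0)\leq(R_j/2)^\gamma$ for $j$ large. To reach a contradiction, it suffices to show that for infinitely many $j$,
\begin{equation}\label{eq:goal}
\{u_j\leq r^\gamma\}\subset M_{\Lambda r}\quad\text{whenever }R_j/2\leq r\leq\min(R_j,T_j).
\end{equation}

If $T_j\leq K_0R_j$, Definition \ref{def:adm}(b) gives $\{u_j\leq T_j^\gamma\}\subset M_{2C_0^2T_j}$. Since $2C_0^2T_j\leq\Lambda R_j/2$, this proves \eqref{eq:goal}.

We can thus assume that $T_j\geq K_0R_j$ for all $j$. Proposition \ref{pro:universal} and Lemma \ref{lem:vertex} show that $U(y)\geq|y|/\la$ for $|y|\geq\la$. Hence $U\geq|y|/\la-1$ on $\cC$. Consider
$$
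W_j=\Big\{v_j<\frac{\rho}{\la R_j}-2\Big\}.
$$
As $\la\geq1/c_0$, this set lies in $M_{K_\Lambda R_j}$ by Lemma \ref{lem:confine}. Proposition \ref{pro:trop}(2) gives $\mu(W_j)=o(R_j^d)$. By Corollary \ref{cor:stab},
$$
v_j\geq\frac{\rho}{\la R_j}-2-o(1)\quad\text{uniformly on }M.
$$
Therefore $\{u_j\leq R_j^\gamma\}\subset M_{4\la R_j}$ for $j$ large. This proves \eqref{eq:goal}, since $\Lambda\geq8\la$. \qed

\section{Complete Calabi-Yau metrics}

\subsection{Proof of Theorems A, B and D}

\subsubsection{Convergence}

For $T\geq1$, let $\beta_T$ be the metric provided by Proposition \ref{pro:balanced} with $\xi=\xi_0$ in the setting of Theorem A, and by Proposition \ref{pro:lc} in the setting of Theorem B. Let $u_T$ be its normalized potential. By \eqref{eq:u},
$$
(dd^cu_T)^n=e^{T^{-\gamma}u_T-g_T}\mu,\qquad g_T=T^{-1}\chi_{\eta_T}-\inf_Mw_T ,
$$
and the constants $\inf_Mw_T$ are uniformly bounded. By Theorem \ref{thm:c0}, the functions $u_T$ are locally uniformly bounded, and $u_T\geq(C^{-1}\rho-C)_+$.

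Proposition \ref{pro:compact} shows that $(u_T)$ is relatively compact in ${\mathcal C}^\infty_{\rm loc}(M)$, and that all limits define complete K\"ahler metrics. A limit $u$ as $T\to+\infty$ satisfies $(dd^cu)^n=c\mu$ for some $c>0$, and
\begin{equation}\label{eq:final}
u\geq0,\qquad C^{-1}\rho^\gamma-C\leq u\leq C(1+\rho)^\gamma .
\end{equation}
After rescaling we have $c=1$. This proves Theorems A and B.

\subsubsection{Distance and volume}

Set $\omega=dd^cu$. By Lemma \ref{lem:gradient} with $\e=0$, the function $\sqrt{1+u}$ is Lipschitz. Together with \eqref{eq:final}, this gives $\rho^{\gamma/2}\leq C(1+\dist(o,\cdot))$.

Conversely, let $R\geq1$, $r=R^{\gamma/2}$ and $z\in M_R$. The ball $W=B(z,r)$ lies in $M_{CR}$. Lemma \ref{lem:barrier} provides a psh function $w\leq0$ on $M_{CR}$ with
$$
w\geq-Cr^2\big(R^{-d}\mu(W)\big)^{1/2n}\qquad\text{and}\qquad(dd^cw)^n\geq\omega^n\ \text{ on }W.
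$$
The arithmetic-geometric mean inequality gives $dd^cw\wedge\omega^{n-1}\geq\omega^n$ on $W$. By the Laplacian comparison theorem, $w-c_n\dist(z,\cdot)^2$ is subharmonic on $W$ for some $c_n>0$. Hence $w(z)\leq-c_nr^2$, and so $\mu(B(z,r))\geq C^{-1}R^d$.

By \eqref{eq:volume}, the number of disjoint balls of radius $r$ centered in $M_R$ is thus bounded independently of $R$. Each connected component of $M_R$ therefore has diameter at most $Cr$. Each component also meets the compact set $M_0$, since $F$ is finite and open. We conclude that $\dist(o,\cdot)\leq CR^{\gamma/2}$ on $M_R$.

Thus $\dist(o,\cdot)^2\asymp\rho^\gamma$ near infinity, and \eqref{eq:volume} gives ${\rm Vol}\,B(o,r)\asymp r^{2d/\gamma}$. As $2d/\gamma=2nd/(n+d)$, Theorem D is proved. \qed

\subsection{Superrigid manifolds}

We now prove Theorem C. Let $A_X(E)$ denote the log discrepancy of a divisor $E$ over $X$, so that $A_X(E)=\ord_E(D)$ for log canonical places. By the Noether-Fano criterion \cite[Theorem 1.26]{CS08}, a birationally superrigid Fano manifold has the following property: if ${\mathcal M}\subset|-mK_X|$ is a linear system without fixed component, then
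\begin{equation}\label{eq:NF}
\ord_E({\mathcal M})\leq m\,(A_X(E)-1)\quad\text{for all exceptional divisors }E.
\end{equation}
Smooth hypersurfaces of degree $n+1$ in $\PP^{n+1}$ are birationally superrigid when $n\geq3$ (see \cite{IM71,dF13}). Their hyperplane sections are anticanonical and irreducible. It thus suffices to prove the first assertion of the theorem.

Let $f=\sigma/s^m$ have degree $m\geq1$. Since $D$ is irreducible, $\sigma$ does not vanish along $D$, and the pencil spanned by $\sigma$ and $s^m$ has no fixed component. If $E$ is an exceptional log canonical place, then $\ord_E(s^m)=mA_X(E)$, so \eqref{eq:NF} gives $\ord_E\sigma\leq m(A_X(E)-1)$. Therefore
\begin{equation}\label{eq:lattice}
-\ord_Ef\geq m\quad\text{for every log canonical place }E,
\end{equation}
the case $E=D$ being obvious.

It remains to make this inequality uniform. The log canonical places correspond to the primitive lattice points of the closed cones $\R^I_{\geq0}$, where $I\subset P$ and $E_I\neq\emptyset$. On these cones we still let $-\tau_f(y)$ be the value on $f$ of the monomial valuation $v_y$, so that $\tau_f(y)=m|y|-v_y(\sigma)$.

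We use the Izumi type theorem \cite[Theorem B]{BFJ14}. For an effective divisor $G$ on $Y$, the function $y\mapsto v_y(G)$ is Lipschitz on the dual complex of $\pi^*D$. Its Lipschitz constant is at most a fixed multiple of
$$
\min_yv_y(G)+\max_J\big|G\cdot H^{n-|J|-1}\cdot E_J\big|,
$$
where $H$ is a fixed ample divisor. For $G=\pi^*(\sigma=0)$, the first term vanishes and the second one is $O(m)$. Hence $\tau_f$ is $C_1m$-Lipschitz on each cone, with $C_1\geq1$ independent of $f$.

Let $y\in\R^I_{\geq0}$ with $|y|=1$. By Dirichlet's theorem there are an integer $1\leq t\leq Q$ and $y'\in\N^I$ such that $|ty-y'|\leq1/(2C_1)$, where $Q$ does not depend on $y$. Since $y'\neq0$, \eqref{eq:lattice} gives
$$
t\,\tau_f(y)\geq\tau_f(y')-m/2\geq m/2 .
$$
Thus \eqref{star} holds with $c=1/(2Q)$. \qed

\subsection{Examples}

\begin{exa}
Let $k\geq2$ and $X=(\PP^k)^k$. Let $D_i$ be a general hypersurface of multidegree $(1,\dots,1,2,1,\dots,1)$, with $2$ in position $i$. Theorem A applies to $D=\sum_iD_i$. The first case is the complement in $\PP^2\times\PP^2$ of two hypersurfaces of bidegrees $(2,1)$ and $(1,2)$, where the volume grows like $r^{8/3}$.
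\end{exa}

\begin{exa}
Let $X$ be a del Pezzo surface and $D$ an irreducible nodal anticanonical curve. The log canonical places are monomial at the node, with weights $(y_1,y_2)$. Let $G\sim_\Q-K_X$ be effective and not contain $D$, and let $i_1,i_2$ be its intersection numbers with the two branches. Then $i_1+i_2\leq K_X^2$, and
$$
v_y(G)\leq\min(y_1i_1,y_2i_2)\leq\tfrac14K_X^2\,(y_1+y_2).
$$
Thus \eqref{star} holds when $K_X^2\leq3$. The resulting metrics have quadratic volume growth, like the ALG gravitational instantons of \cite{Hei12}.
\end{exa}

\begin{exa}\label{exa:max}
Let $n\geq3$ and consider
$$
M=\big\{z_0z_1\cdots z_n+z_0^n+z_1^{n+1}+\cdots+z_n^{n+1}=t\big\}\subset\C^{n+1}.
$$
For all but finitely many $t\in\C$, the closure $X\subset\PP^{n+1}$ is smooth. The section at infinity $D$ has a single singular point, with local equation $z_1\cdots z_n+\sum_iz_i^{n+1}=0$. This equation degenerates to $z_1\cdots z_n=0$, so $(X,D)$ is log canonical by \cite{DK01}. All the monomial divisorial valuations with weights close to the ray of $(1,\dots,1)$ are log canonical places, hence $d=n$.

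By Theorems C and D, $M$ carries a complete Calabi-Yau metric whose potential is comparable to $(\log|z|)^2$ at infinity, and whose volume grows like $r^n$.
\end{exa}

The openness of $\cK$ is essential in Step 2 of Proposition \ref{pro:universal}, and it fails when the classes $D_i|_Z$ satisfy a linear relation. We end with two questions that our method leaves open.

\begin{quest}
Does Theorem A hold for all simple normal crossing divisors with $k<n$ ample components?
\end{quest}

\begin{quest}
Is the limit in Theorem D unique up to scaling?
\end{quest}

\end{document}
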